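\documentclass[10pt]{article}
\usepackage{a4wide,amssymb,amsfonts,amsmath}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\def\C{\mathbb{C}}
\def\A{\mathbb{A}}
\def\m{\mathfrak{m}}
\def\CO{{\cal O}}
\def\CK{{\cal K}}
\def\CW{{\cal W}}
\def\cl{{\rm cl}}
\def\End{{\rm End}}
\def\Ext{{\rm Ext}}
\def\Frac{{\rm Frac}}
\def\Spec{{\rm Spec}}
\def\gr{{\rm gr}\,}
\def\der{\partial}
\def\ra{\rightarrow}

\begin{document}

\title{On the classical limit of an endomorphism of the Weyl algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A_n$ be the $n$th Weyl algebra and $P_n$ the polynomial Poisson algebra in $2n$ variables, both over a field $K$ of characteristic zero. Modulo a large prime $p$, an endomorphism $\varphi$ of $A_n$ induces a Poisson endomorphism of the centre. This is what ties the Conjecture of Dixmier to the Jacobian Conjecture. We prove that the induced map does not depend on $p$: it is the reduction of a single endomorphism $\cl(\varphi)$ of $P_n$, defined over $K$. The same holds for the matrix algebras $M_r(A_n)$. Over $\C$, the Poisson endomorphisms obtained from these matrix algebras are exactly the limits at $\hbar=0$ of algebraic families of their endomorphisms. Consequently, the matrix form of the Conjecture of Dixmier for $A_1$ is equivalent to the Jacobian Conjecture for those plane maps that have an algebraic deformation quantization.
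\end{abstract}

\section{Introduction}

In this paper $K$ is a field of characteristic zero. The {\em Weyl algebra} $A_n=A_n(K)$ has generators $(Z_1,\ldots,Z_{2n})=(X_1,\ldots,X_n,Y_1,\ldots,Y_n)$, where $[Y_i,X_j]=\delta_{ij}$ and $[X_i,X_j]=[Y_i,Y_j]=0$. For an element $\hbar$ of a commutative ring $\CO$, the $\CO$-algebra $A_n^\hbar(\CO)$ is defined in the same way, with $[Y_i,X_j]=\hbar\delta_{ij}$. The corresponding Poisson algebra is $P_n=K[z_1,\ldots,z_{2n}]$. A Poisson endomorphism $f$ of $P_n$ is identified with the symplectic polynomial map with components $f_i:=f(z_i)$, and $\Gamma_f$ is the graph of this map. For $n=1$ these are the plane maps with Jacobian 1.

The objects we consider are defined over a finitely generated subring $R\subset K$, and can be reduced modulo the maximal ideals $\m$ of $R$. We write $k=R/\m$ and $p={\rm char}(k)$. A property holds for {\em almost all} $\m$ if it holds at the closed points of a dense open subset of $\Spec(R)$. It holds for {\em densely many} $\m$ if it holds on a Zariski dense set of closed points. Neither notion changes when $R$ is enlarged, and we enlarge $R$ freely. The map
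$$F=\sum F_\alpha z^\alpha\;\mapsto\; F^{[p]}:=\sum F_\alpha^pZ^{p\alpha}$$
is a ring isomorphism from $k[z]$ onto the centre of $A_n(k)$, over which $A_n(k)$ is an Azumaya algebra of degree $p^n$. So a finitely generated $A_n(k)$-module is a coherent sheaf on $\A_k^{2n}$. The cycle of this sheaf, divided by $p^n$, is its {\em $p$-cycle} \cite{Kon}. An $A_n$-bimodule is a module over $A_n\otimes A_n^{op}\simeq A_{2n}$, and its $p$-cycle lies in $\A^{2n}\times\A^{2n}$. We use coordinates $z$ for the right action and $z'$ for the left action, so that $\Gamma_f=\{z'=f(z)\}$.

\medskip

{\bf The Problem of Dixmier, \cite{Dix}}: {\em must every endomorphism of $A_1$ be invertible?}

\medskip

Several consequences of a positive answer were proved directly by Bavula \cite{Bav}. A solution has been announced by Zheglov \cite{Zhe}; it is not used here. The {\em generalized} conjecture, that every endomorphism of $M_r(A_1)$ is invertible for every $r$, is open \cite{KBF}. For $n\geq3$ the algebra $A_n$ has non-invertible endomorphisms, because of Alp\"oge's counterexample to the Jacobian Conjecture (see \cite{KBF}).

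Tsuchimoto \cite{Tsu} and Belov-Kanel and Kontsevich \cite{BK05,BK07} attached to an endomorphism $\varphi$ of $A_n$ a Poisson endomorphism $f_\m$ over each $k$ of large characteristic, by restricting $\varphi$ to the centre. This construction raises two questions. Do the maps $f_\m$ come from one map in characteristic zero? If they do, how is that map related to the ordinary passage to the limit $\hbar\ra0$? The four theorems below answer both.

\begin{theorem}\label{T1}
Let $\varphi$ be a $K$-algebra endomorphism of $M_r(A_n)$, $r\geq 1$. There is a unique Poisson endomorphism $f=\cl(\varphi)$ of $P_n$, with coefficients in $K$, such that
$$\varphi(Z_i^p)=f_i^{[p]},\qquad i=1,\ldots,2n,$$
modulo almost all $\m$. Moreover, $\cl(\varphi\psi)=\cl(\varphi)\cl(\psi)$, and $\varphi$ is invertible iff $\cl(\varphi)$ is. For $r=1$ the map $\cl$ is injective.
\end{theorem}

\begin{theorem}\label{T2}
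For a Poisson endomorphism $f$ of $P_n(\C)$ the following are equivalent.
\begin{enumerate}
\item $f=\cl(\varphi)$ for some $r$ and some endomorphism $\varphi$ of $M_r(A_n)$.
\item There is a holonomic $A_n$-bimodule whose $p$-cycle is $\Gamma_f$ for densely many $\m$.
\item There are a local ring $\CO$ of a point on a smooth complex algebraic curve, an element $\hbar\neq0$ of its maximal ideal, and an $\CO$-algebra endomorphism of $M_r(A_n^\hbar(\CO))$, for some $r$, whose reduction modulo the maximal ideal acts as $f$ on the centre $P_n$ of $M_r(P_n)$.
\end{enumerate}
\end{theorem}

We call such maps $f$ {\em quantizable}. The definition makes sense over any field isomorphic to $\C$, for example over the algebraic closure of the function field of a complex curve.

\begin{theorem}\label{T3}
\begin{enumerate}
\item If $f$ is quantizable then so is $t^{-1}f(tz)$, for every $t\in\C^*$.
\item In an algebraic family of Poisson endomorphisms over a smooth irreducible complex curve, if the generic member is quantizable then every member is.
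\end{enumerate}
\end{theorem}

The substitution $Z\mapsto tZ$ changes the Planck constant. So statement 1 says that a map which can be quantized for one value of this constant can be quantized for all values. All three theorems rest on the next one.

\begin{theorem}\label{T4}
Let $f$ be a Poisson endomorphism of $P_n(\C)$ and $M$ a holonomic $A_n$-bimodule. If the $p$-cycle of $M$ is $\Gamma_f$ for densely many $\m$, then it is $\Gamma_f$ for almost all $\m$.
\end{theorem}

{\it Remarks}. 1. For automorphisms, independence of the prime was conjectured in \cite{BK05}. Proofs in that case have been proposed by Kanel-Belov, Elishev and Yu \cite{KEY1,KEY2}. Our argument does not require invertibility.

2. Kontsevich \cite{Kon} conjectured, and Dodd \cite{Dodd} asserted, an existence theorem under which every $f$ would be quantizable. Kanel-Belov and Fedorov \cite[Theorem 1.4]{KBF} showed that it fails for Long's endomorphism of $P_2$ \cite{Long}. So the conditions of Theorem \ref{T2} are a real restriction. By Theorems \ref{T2} and \ref{T4}, Long's map is not the classical limit of any endomorphism of $A_2^\hbar(\C[\hbar])$.

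3. The paper \cite{KBF} is the closest to this one. It treats lifting along an ultrafilter and lifting at almost all primes separately. For graphs, Theorem \ref{T4} shows that the first implies the second.

\begin{corollary}\label{C5}
\begin{enumerate}
\item A non-invertible endomorphism of $M_r(A_1(K))$ yields a counterexample to the plane Jacobian Conjecture over the same field $K$.
\item The generalized Conjecture of Dixmier over $\C$ holds iff every plane map with Jacobian 1 that satisfies condition 3 of Theorem \ref{T2} is invertible.
\end{enumerate}
\end{corollary}

{\it Proof}. By Theorem \ref{T1}, $\varphi$ is invertible iff $\cl(\varphi)$ is. Theorem \ref{T2} says which maps occur as $\cl(\varphi)$. $\Box$

\medskip

We do not settle the Problem of Dixmier. Corollary \ref{C5} identifies its generalized form with a precise part of the plane Jacobian Conjecture, described without reference to characteristic $p$.

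The idea of the proof of Theorem \ref{T4} is to introduce a Planck constant into $M$. We view $M$ as a flat connection and rescale its irregular type, using a theorem of Mochizuki. The graph $\Gamma_f$ is isolated among the Lagrangian subvarieties with the same behaviour at infinity (Proposition \ref{isol}). Hence the $p$-cycle cannot move in the resulting family, and it can be read off at $\hbar=0$, where it does not depend on $p$. Esnault and Groechenig \cite{EG} used rigidity and degeneration to Higgs bundles to control $p$-curvature on projective varieties, and that is the model for this strategy.

\medskip

{\it Question 1. Can one always take $r=1$ in Theorem \ref{T2}?} For $n=1$, a positive answer would make the generalized conjecture equivalent to the original one.

\section{Spectral polynomials, proof of Theorem \ref{T4}}\label{S2}

In this section $N:=2n$, and bimodules are regarded as $A_N$-modules.

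Let $M$ be a holonomic $A_N$-module. Choose linear Darboux coordinates $(x,\xi)$ on $\A^{2N}$ such that the Lagrangian subspace $\{x=0\}$ is generic. A cone of dimension $N$ meets a generic Lagrangian subspace only at $0$. Applied to the Bernstein characteristic variety, this shows that $M$ is finitely generated over $K[x]$ (an observation of Bernstein, see \cite{Eti}). Hence $M$ is projective over $K[x]$, and so free. Thus $M=K[x]^m$, and the $\xi_i$ act as commuting operators $\nabla_i=\der_i+B_i$. We write $X=\Spec\, K[x]$.

Consider such a connection over a perfect field of characteristic $p$, with $\deg B_i\leq b$. The operators $\nabla_i^p$ are $k[x]$-linear, commute with the connection, and have entries of degree at most $pb$. So there is a unique polynomial $\chi(x,v,w)$, where $v=(v_1,\ldots,v_N)$, such that
$$\chi^p=\det\Big(w^p-\sum v_i^p\nabla_i^p\Big),\qquad \deg_x\chi\leq mb.$$

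{\it Definition}. The polynomial $\chi$ is the {\em spectral polynomial} of $\nabla$. For a scalar $\hbar$, the spectral polynomial of $\hbar\nabla$ is defined by the same formula with $\hbar\nabla_i$ in place of $\nabla_i$.

\medskip

Over the algebraic closure of $k(x)$,
\begin{equation}\label{split}
\chi=\prod_{j=1}^m\big(w-v\cdot\xi^{(j)}\big),
\end{equation}
where the $\xi^{(j)}$ are the points of the $p$-cycle over the generic point of $X$. Every component of the $p$-cycle dominates $X$, so $\chi$ and the $p$-cycle determine each other. For an $N$-dimensional variety $L\subset\A^{2N}$ that is finite over $X$, in any characteristic, formula (\ref{split}) defines a polynomial $\chi_L$.

We use the Theorem of Bitoun \cite{Bit}: {\em the support of the $p$-cycle of a holonomic module is Lagrangian for almost all $\m$.}

\medskip

{\bf Polar types}. For Puiseux series in $s^{-1}$, the symbol $O(1)$ means `of degree at most 0 in $s$'. Consider a connection over $F(s)$, where ${\rm char}(F)=0$, and put $\theta=s\nabla_s$. By the Hukuhara--Levelt--Turrittin theorem, over some field $\overline F((s^{-1/q}))$ there is a basis in which
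\begin{equation}\label{HLT}
\theta=s\der_s+{\rm diag}(\gamma_1,\ldots,\gamma_m)+B,\qquad \gamma_j\in s^{1/q}\overline F[s^{1/q}],\quad B=O(1).
\end{equation}
The unordered list $(\gamma_j)$ is the {\em polar type}. It does not depend on the basis, and it is unchanged by extensions of $F$. After truncation, the change of basis involves only finitely many coefficients. So (\ref{HLT}) survives generic specialization and reduction modulo almost all $\m$.

The next two lemmas are variants of arguments of Katz \cite{Katz}.

\begin{lemma}\label{polar}
For almost all $\m$, the eigenvalues of $\theta^p-\theta$ are $\gamma_j^p+O(1)$, $j=1,\ldots,m$.
\end{lemma}

{\it Proof}. Reduce (\ref{HLT}) modulo $\m$. Put $G_{ij}=-B_{ij}/(\gamma_i-\gamma_j)$ if $\gamma_i\neq\gamma_j$, and $G_{ij}=0$ otherwise. The change of basis $1+G$ preserves the form (\ref{HLT}). It lowers the largest degree of the entries $B_{ij}$ with $\gamma_i\neq\gamma_j$ by at least $1/q$. Iterating and passing to the limit, we may assume that these entries vanish.

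On the block belonging to $\gamma$ we have $\theta=\theta_0+\gamma$, where $\theta_0=s\der_s+O(1)$. The exponents occurring in $\gamma$ are nonzero modulo $p$, so $(s\der_s)^{p-1}\gamma=\gamma$. By Jacobson's formula, $\theta^p-\theta=\gamma^p+(\theta_0^p-\theta_0)$, and the last term is a matrix which is $O(1)$. $\Box$

\begin{lemma}\label{limit}
Let $C$ be a smooth irreducible complex curve with function field $\CK$, let $0\neq\hbar\in\CK$ vanish at a point $c$, and let $\nabla$ be a flat connection on $\CK[x]^m$. Let $\chi_\m$ be the spectral polynomial of $\hbar\nabla$ at the generic point of the reduction $C_\m$. Suppose that, for densely many $\m$, $\chi_\m$ is the reduction of a fixed polynomial $\chi_0\in\C[x,v,w]$. Then, for almost all $\m$, $\chi_\m^p$ is regular at $c$, with value $\chi_0^p$.
\end{lemma}

{\it Proof}. Let $\nu$ be the Gauss extension of ${\rm ord}_c$ to $\CK(x,v)$. The operator $\theta=\hbar\sum v_i\nabla_i$ lies over the derivation $\hbar\sum v_i\der_i$, which strictly increases $\nu$. Choose a cyclic vector $e$, with
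$$\theta^me+a_1\theta^{m-1}e+\cdots+a_me=0.$$
After passing to a ramified cover of $C$, choose $\pi\in\CK$ with $\nu(\pi)=\max\{0,\max_i(-\nu(a_i)/i)\}$. Take $\pi=1$ if this number is $0$. The operator $\pi\theta$ preserves the lattice with basis $(\pi\theta)^je$, $0\le j<m$. On the residue space it induces a linear map, with characteristic polynomial
$$h(w)=w^m+\sum\overline{\pi^ia_i}\,w^{m-i}\in\C(x,v)[w].$$
If $\nu(\pi)>0$ then $h\neq w^m$.

All this persists modulo almost all $\m$, where $\theta^p=\hbar^p\sum v_i^p\nabla_i^p$. Hence $(\pi^m\chi_\m(x,v,w/\pi))^p$ is regular at $c$, with value $h^p$. If $\nu(\pi)>0$, the hypothesis gives $h=w^m$ modulo densely many $\m$, a contradiction. So $\pi=1$. Then $h=\chi_0$ modulo densely many $\m$, and therefore $h=\chi_0$. $\Box$

\medskip

{\bf The graph at infinity}. Fix $f$ and put $L=\Gamma_f$. The map $\iota(z)=(z,f(z))$ identifies $L$ with $\A^N$, so the $x_i$ and $\xi_i$ become polynomials in $z$. As $L$ is Lagrangian, $\sum\xi_idx_i=dS$ for a polynomial $S(z)$. Let $\deg$ be the total degree in $z$, extended to rational functions. For a generic choice of $\{x=0\}$,
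\begin{equation}\label{generic}
L\ra X \mbox{ is finite, and the entries of } H:=(\der\xi_i/\der x_j) \mbox{ have degree at most } 0.
\end{equation}
To see the second property, specialize the tangent space of $L$ to the residue field of the valuation $-\deg$. This gives a Lagrangian subspace, and the property says that $\{x=0\}$ is transversal to it.

Let $K_0\subset\C$ be a countable algebraically closed field of definition of these data. Let $E$ be the Galois closure of $K_0(z)$ over $K_0(x)$, and extend $\deg$ to $E$ in any way. The next lemma is the place where it matters that $L$ is a graph.

\begin{lemma}\label{sep}
If $\sigma\in{\rm Gal}(E/K_0(x))$ and $\sigma z\neq z$, then $\deg(\sigma S-S)>0$.
\end{lemma}

{\it Proof}. The residue characteristic is zero, so $\deg(\der u/\der z_j)\leq\deg u-1$ for all $u\in E$. Suppose that $\deg(\sigma S-S)\leq0$. Put $\Delta=\iota(\sigma z)-\iota(z)$. Then $x(\Delta)=0$, and for the symplectic form $\Omega=\sum d\xi_i\wedge dx_i$ we get
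$$\Omega(\Delta,\der\iota/\der z_j)=\sum_i(\sigma\xi_i-\xi_i)\frac{\der x_i}{\der z_j}=\frac{\der(\sigma S-S)}{\der z_j}.$$
This has degree at most $-1$.

The Jacobian matrix of $f$ is invertible. So $\Delta=\tau+(e,0)$, where $\tau$ is tangent to $L$ at $\iota(z)$. Since $L$ is Lagrangian, $\tau$ does not contribute to the pairings above. These pairings are therefore the coordinates of $e$, up to order and sign, and $\deg e\leq-1$. Now $x(\tau)=-x(e,0)$ and $\xi(\tau)=Hx(\tau)$. By (\ref{generic}), $\deg\tau\leq-1$. Thus $\deg(\sigma z-z)\leq-1$, which gives
$$\deg(\sigma u-u)<\deg u\qquad\mbox{for all } 0\neq u\in K_0(z).$$
Hence $\sigma$ extends to the completion of $K_0(z)$, is linear over the completion of $K_0(x)$, and does not change leading terms. The first completion is obtained from the second by an unramified extension followed by the extraction of a root of a uniformizer. By Hensel's Lemma, $\sigma$ is the identity on it. So $\sigma z=z$. $\Box$

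\medskip

Call a point $a\in\C^N$ {\em general} if its coordinates are algebraically independent over $K_0$. The line $z=sa$ in $L$ projects to a curve $s\mapsto x(sa)$ in $X$. For any polynomial $\chi(x,v,w)$ put
$$\chi^a(s,w):=\chi\Big(x(sa),\,s\frac{d}{ds}x(sa),\,w\Big),\qquad w_a:=s\frac{d}{ds}S(sa).$$
The $p$-curvature commutes with pullback. So if $\chi$ is the spectral polynomial of a connection, then the $p$th powers of the roots of $\chi^a$ are the eigenvalues of $\theta^p-\theta$ for its pullback to the $s$-line.

For general $a$, the substitution $z=sa$ embeds $K_0(z)$ in $\C(s)$ and preserves degrees. The roots of $\chi_L^a$ are the series $s\frac{d}{ds}(\sigma S)$. By Lemma \ref{sep}, one of them is $w_a$, and each of the others differs from $w_a$ by a series of positive degree. The sum of these positive degrees is
$$\kappa_a:=\deg_s(\der_w\chi_L^a)(s,w_a).$$
This gives the following implication, over $\C$ and modulo almost all $\m$:
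\begin{equation}\label{close}
\mbox{the roots of $\chi^a$ match those of $\chi_L^a$ up to } O(1)\quad\Longrightarrow\quad\deg_s\chi^a(s,w_a)\leq\kappa_a.
\end{equation}

Let $m$ be the degree of $L$ over $X$, and fix $d\geq\deg_x\chi_L$. Choose a finite set $\Pi$ of general points on which no nonzero polynomial of degree at most $(d+m+1)\deg f$ vanishes identically. Let $\CW$ be the set of polynomials $\chi$ of the form (\ref{split}), with $\deg_x\chi\leq d$, such that
\begin{enumerate}
\item the algebraic 1-forms $\sum_i\xi^{(j)}_idx_i$, $j=1,\ldots,m$, are distinct and closed, and
\item $\deg_s\chi^a(s,w_a)\leq\kappa_a$ for all $a\in\Pi$.
\end{enumerate}
At a simple root one has $\xi_i=-\der_{v_i}\chi/\der_w\chi$. So condition 1 is constructible in the coefficients of $\chi$, uniformly in the characteristic. Condition 2 is linear.

\begin{proposition}\label{isol}
The polynomial $\chi_L$ is an isolated point of $\CW$.
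\end{proposition}

{\it Proof}. If not, there is a formal arc $\chi_L+\epsilon^l\delta+\cdots$, with $\delta\neq0$, whose generic point lies in $\CW$. By Hensel's Lemma, the root $v\cdot\xi$ of $\chi_L$ lifts to a root $v\cdot(\xi+\epsilon^l\eta+\cdots)$. Here $\eta_i\in\C(z)$, the form $\omega:=\sum\eta_idx_i$ is closed, and
\begin{equation}\label{var}
\delta(x,v,v\cdot\xi)+(\der_w\chi_L)(x,v,v\cdot\xi)\,(v\cdot\eta)=0.
\end{equation}
Since $\deg_w\delta<m$ and $\chi_L$ is the minimal polynomial of $v\cdot\xi$, we have $\omega\neq0$.

We first show that $\omega$ is regular on $L$. Let $D\subset L$ be a prime divisor, with ramification index $e$ over $X$. As $L$ is smooth, its geometric fibre over the generic point of the image of $D$ is a curvilinear subscheme of the $\xi$-space. A generic linear form $v\cdot\xi$, $v\in\C^N$, generates the algebra of this fibre. By Nakayama's Lemma it generates the coordinate ring of $L$ locally over that point. So $(\der_w\chi_L)(x,v,v\cdot\xi)$ generates the different there, and it vanishes to order $e-1$ along $D$. By (\ref{var}), the $\eta_i$ have poles of order at most $e-1$ along $D$.

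Near a general point of $D$, the projection to $X$ has the form $(u,y)\mapsto(u^e,y)$. Hence $\omega=\alpha\,du+\sum\beta_idy_i$ with $\alpha$ regular. Since $\omega$ is closed, $\der_u\beta_i=\der_{y_i}\alpha$ is regular, and so is $\beta_i$. Thus $\omega$ has no poles.

Therefore $\omega=dF$ for a polynomial $F(z)$ with $F(0)=0$. By (\ref{var}), $\deg\eta_i\leq(d+m)\deg f$, so $\deg F\leq(d+m+1)\deg f$. For $a\in\Pi$, substitute $z=sa$ and $v=s\frac{d}{ds}x(sa)$ in (\ref{var}):
$$\delta^a(s,w_a)+(\der_w\chi_L^a)(s,w_a)\cdot s\frac{d}{ds}F(sa)=0.$$
The first term has degree at most $\kappa_a$, by condition 2. So the polynomial $s\frac{d}{ds}F(sa)$ is constant, hence zero. Then $F(a)=0$ for all $a\in\Pi$, and $F=0$. This contradicts $\omega\neq0$. $\Box$

\medskip

By Proposition \ref{isol}, there is a polynomial function $\Phi$ of the coefficients of $\chi$ such that $\Phi(\chi_L)=1$ and $\Phi$ vanishes on the rest of $\CW$. Multiplying it by a suitable coefficient of the discriminant, we arrange that $\Phi$ also vanishes at every $\chi$ with a multiple root. By Chevalley's theorem, these properties of $\Phi$ hold over $\overline k$ for almost all $\m$.

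\medskip

{\bf Rescaling the irregular type}. The next statement combines the resolution of turning points (Kedlaya \cite{Ked}, Mochizuki \cite[Theorem 16.2.1]{Moc}) with Mochizuki's deformation of good lattices \cite[Sections 4.4 and 4.5]{Moc}.

\begin{theorem}\label{KM}
Let $M$ be an algebraic vector bundle with a flat connection on $X=\A^N_\C$. There are a smooth projective variety $\overline X\supset X$ with normal crossing boundary $D$, a disc $U\ni1$ with coordinate $T$, and a holomorphic vector bundle on $\overline X\times U$ with a flat meromorphic connection having poles on $D\times U$, with the following properties.
\begin{enumerate}
\item At $T=1$ the meromorphic connection is the one defined by $M$.
\item At each point of $D\times\{1\}$, after extracting roots of the local equations of the components of $D$ and completing, the connection has the form $d+{\rm diag}(d(Tg_j))+(\mbox{a logarithmic form})$ in a suitable meromorphic basis. The functions $g_j$ do not depend on $T$.
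\end{enumerate}
\end{theorem}

\begin{corollary}\label{family}
Let $M$ be as in Theorem \ref{KM}, of rank $m$. There is an integer $b$ with the following property. Given finitely many non-constant polynomial curves $\A^1\ra X$, there are a smooth irreducible affine curve $C$, a point $c_0\in C$, a non-constant unit $T\in\CO(C)$ with $T(c_0)=1$, and a flat connection $\nabla$ on $\CO(C)[x]^m$, such that
\begin{enumerate}
\item the matrices of $\nabla$ have degree at most $b$ in $x$, and the fibre at $c_0$ is $M$;
\item along each given curve, the polar type of the generic fibre is $T$ times that of $M$.
\end{enumerate}
\end{corollary}

{\it Proof}. Put $T=1+\epsilon$ in Theorem \ref{KM}, and keep only the derivatives along $\overline X$. By GAGA and Grothendieck's existence theorem, we get an algebraic vector bundle with a meromorphic connection on $\overline X\times\Spec\,\C[[\epsilon]]$. Over $\C[[\epsilon]][x]$ this bundle is free, by the Quillen--Suslin theorem. So the connection is given by polynomial matrices. Let $b$ bound their degrees.

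Logarithmic forms pull back to logarithmic forms. So, by property 2, the polar type over $\C((\epsilon))$ along any of the curves is $T$ times that of $M$.

Let $V$ be the spectrum of the $\C$-subalgebra of $\C[[\epsilon]]$ generated by $T^{\pm1}$ and the coefficients of the matrices. It is an irreducible variety with a marked point $\epsilon=0$, and $T$ is not constant on it. The assertion about polar types holds on a dense open subset of $V$. Take an irreducible curve through the marked point and through a point of this open set where $T\neq1$. Let $C$ be its normalization. $\Box$

\medskip

{\bf Proof of Theorem \ref{T4}}. Choose $(x,\xi)$ so that $M$ is free over $\C[x]$ and (\ref{generic}) holds. For densely many $\m$, the spectral polynomial of $M$ is $\chi_L$. In particular, $M$ has rank $m$. Take $b$ from Corollary \ref{family}, put $d=mb$, and choose $\Pi$ and $\Phi$ as above. Apply Corollary \ref{family} to the curves $x(sa)$, $a\in\Pi$, and put $\hbar=T^{-1}$. For a $\overline k$-point $c$ of $C_\m$, let $\chi_c$ be the spectral polynomial of $\hbar\nabla$ at $c$. The coefficients of $\chi_c^p$ are regular functions of $c$.

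\medskip

{\em Claim 1: For almost all $\m$ and all but finitely many $c$, if $\Phi(\chi_c)\neq0$ then $\chi_c=\chi_L$.}

\medskip

Let $a\in\Pi$. By Lemma \ref{polar}, the polar type of $M$ along $x(sa)$ matches the roots of $\chi_L^a$ up to $O(1)$ modulo densely many $\m$. Hence it matches them over $\C$.

Now apply Lemma \ref{polar} and the Theorem of Bitoun to the generic fibre of $\nabla$. The factor $\hbar$ cancels the factor $T$ in the polar type. So, on a dense open subset of the model of $C$ over $R$, the roots of $\chi_c^a$ match those of $\chi_L^a$ up to $O(1)$, and the $p$-cycle is Lagrangian. For almost all $\m$, the curve $C_\m$ is geometrically irreducible and this open set contains all but finitely many of its points. If $c$ is such a point and $\Phi(\chi_c)\neq0$, then $\chi_c$ has distinct roots, and $\chi_c\in\CW$ by (\ref{close}). Hence $\chi_c=\chi_L$.

\medskip

{\em Claim 2: For densely many $\m$, $\chi_c=\chi_L$ for all $c$.}

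\medskip

For densely many $\m$ we have $\chi_{c_0}=\chi_L$. Then the open set $\{c\,|\,\Phi(\chi_c)\neq0\}$ is non-empty. By Claim 1, $\chi_c=\chi_L$ on a dense subset of $C_\m$, and hence everywhere.

\medskip

{\em Claim 3: For almost all $\m$, $\chi_c=\chi_L$ for all $c$.}

\medskip

The non-constant function $\hbar$ has a zero $c_\infty$ on the smooth completion of $C$. By Claim 2 and Lemma \ref{limit}, for almost all $\m$ the map $c\mapsto\chi_c^p$ extends to $c_\infty$, with value $\chi_L^p$. So $\Phi(\chi_c)$ is not identically zero, and Claim 1 applies as before.

Taking $c=c_0$ in Claim 3 proves the theorem. $\Box$

\medskip

The operators $x_i$ and $\hbar\nabla_i$ make the generic fibre of the family a module over $A_N^\hbar$. Its $p$-cycles are defined, as before, through the $p$th powers of the generators. So Claim 3 also gives the following.

\begin{corollary}\label{hbar}
Under the hypothesis of Theorem \ref{T4}, there are a function field $\CK$ of a complex curve, a non-constant element $\hbar\in\CK$, and a holonomic $A_n^\hbar(\CK)$-bimodule whose $p$-cycle is $\Gamma_f$ for almost all $\m$.
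\end{corollary}

\section{Proofs of Theorems \ref{T1}, \ref{T2} and \ref{T3}}\label{S3}

In this section the first three theorems are deduced from Theorem \ref{T4} and Corollary \ref{hbar}. We use generic freeness for finitely generated $A_n(R)$-modules and for their associated graded modules.

We also use two facts about $A=A_n(K)$ and $A=A_n^\hbar(\CO)$, where $\CO$ is a discrete valuation ring \cite[Chapters 7, 11 and 12]{MR}. First, $A$ is Noetherian of finite global dimension. So a finitely generated module $P$ is projective if $\Ext^i_A(P,A)=0$ for all $i>0$. Second, finitely generated projective $A$-modules are stably free, and those of large rank are free. So if $P$ is projective of rank one, then $P^r\simeq A^r$ for large $r$.

The following lemma is close to results of \cite{KBF}. We include a proof.

\begin{lemma}\label{proj}
Let $M$ be a holonomic $A_n$-bimodule.
\begin{enumerate}
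\item Suppose that, for densely many $\m$, the left action of each $Z_i^p$ on $M_\m$ equals the right action of $f_i^{[p]}$. Then, after localizing $R$, the model $M_R$ is a finitely generated right $A_n(R)$-module.
\item Suppose that the $p$-cycle of $M$ is $\Gamma_f$ for almost all $\m$. Then the two actions in statement 1 agree for almost all $\m$, and $M$ is a projective right module of rank one.
\end{enumerate}
\end{lemma}

{\it Proof}. 1. Give the right generators weight 1 and the left generators weight $\deg f+1$, and choose a good filtration on $M_R$. We may assume that the graded pieces of $\gr M_R$ and of $\gr M_R/(z)\gr M_R$ are free over $R$. For $\m$ as in the hypothesis, the symbols $(z_i')^p$ kill $\gr M_\m$. So $\gr M_\m/(z)\gr M_\m$ is finite dimensional. Hence $\gr M_R/(z)\gr M_R$ has finite rank, and the assertion follows.

2. In the coordinates of Section \ref{S2}, $M_\m$ is free over $k[x]$. So it is a Cohen--Macaulay module over the centre. At the generic point of $\Gamma_f$ it has length $p^{2n}$, the least possible for a nonzero module over an Azumaya algebra of degree $p^{2n}$. The ideal of $\Gamma_f$ therefore kills $M_\m$ generically, and hence everywhere. As $\Gamma_f$ is smooth, $M_\m$ is a vector bundle of rank $p^{2n}$ on it. So $M_\m$ is a projective right $A_n(k)$-module of rank one.

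By statement 1 and generic freeness, the modules $\Ext^i_{A_n}(M,A_n)$ commute with reduction modulo almost all $\m$. Thus they vanish for $i>0$. The rank is also preserved by reduction. $\Box$

\medskip

{\bf Proof of Theorem \ref{T1}}. All irreducible representations of $M_r(A_n(\overline k))$ have dimension $rp^n$, so they remain irreducible when restricted along $\varphi$. Hence $\varphi(Z_i^p)$ acts as a scalar in each of them, and so it is central. Thus $\varphi(Z_i^p)=f_{\m,i}^{[p]}$, where the degree of $f_{\m,i}\in k[z]$ is bounded independently of $\m$.

Consider the bimodule $M=\varphi(e_{11})A_n^r$, with left action through $\varphi$. It is holonomic, because the left action of a generator raises degrees by a bounded amount. As a right module it is projective of rank one. So its $p$-cycle is the graph of $f_\m$. By the Theorem of Bitoun, $f_\m$ is a Poisson endomorphism for almost all $\m$.

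Regard the maps $f_\m$ as closed points of the affine space of coefficients over $R$. Their closure has an irreducible component $\Spec(R_1)$ which dominates $\Spec(R)$ and in which they are dense. Let $f$ be the tautological polynomial map over the domain $R_1$. It agrees with $f_\m$ at densely many maximal ideals of $R_1$. In particular, it is a Poisson endomorphism. Embed $R_1$ in $\C$. By Theorem \ref{T4}, $f$ agrees with $f_\m$ at almost all maximal ideals of $R_1$.

A map with this property is unique. So the images of $f$ under any two $R$-embeddings of $R_1$ in a field coincide. Hence $f$ is defined over $\Frac(R)\subseteq K$. Uniqueness also gives $\cl(\varphi\psi)=\cl(\varphi)\cl(\psi)$. So $\cl(\varphi)$ is invertible if $\varphi$ is.

Conversely, let $f$ be invertible. Modulo almost all $\m$, $\varphi$ is a homomorphism of Azumaya algebras of equal degree that is bijective on centres. So it is bijective. Apply Lemma \ref{proj}.(1) to the bimodule $M_r(A_n)$ and the map $f^{-1}$, with the two sides interchanged. It shows that the cokernel of $\varphi$ over $R$ is a finitely generated left $A_n(R)$-module. Almost all its reductions are zero. By generic freeness, $\varphi$ is surjective. It is injective because $M_r(A_n)$ is simple.

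Finally, let $r=1$ and $\cl(\varphi)=\cl(\psi)=f$. Modulo almost all $\m$, both maps identify $A_n(k)$ with the base change of $A_n(k)$ along $f$. So they differ by an automorphism that is trivial on the centre. The centre has trivial Picard group, so this automorphism is inner. The units of $A_n(k)$ are scalars, so it is the identity. Hence $\varphi=\psi$. $\Box$

\medskip

Until Theorem \ref{T2} is proved, `quantizable' refers to its condition 2. By Theorem \ref{T4}, we may read `almost all' for `densely many' in that condition.

\medskip

{\bf Proof of Theorem \ref{T3}}. 2. Let $(f_c)_{c\in C}$ be the family, and fix a point $c$. After passing to a finite cover of $C$, the bimodule attached to the generic member is defined over the function field of $C$. Shrink $C$ so that it is affine and $c$ is cut out by a function $\pi$. Choose a finitely generated $A_{2n}(\CO(C))$-submodule $\Lambda$ that spans the bimodule. Choose a model over $R\subset\C$ such that $\Lambda_R/\pi\Lambda_R$ is free over $R$. Then $\pi$ acts injectively on $\Lambda_\m$.

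Over the centre, $\Lambda_\m$ is a family of coherent sheaves parametrized by $C_\m$, and it is flat at $c$. For almost all $\m$, its fibre at a general point $c'$ has $p$-cycle $\Gamma_{f_{c'}}$. The graphs form a closed family that is smooth over $C_\m$. Cycles specialize in flat families, so the fibre at $c$ has $p$-cycle $\Gamma_{f_c}$. Almost all reductions preserve the Hilbert function, so $\Lambda/\pi\Lambda$ is holonomic. Thus $f_c$ is quantizable.

1. In Corollary \ref{hbar}, adjoin $t=\sqrt\hbar$. Dividing the generators by $t$ turns $A_n^\hbar$ into $A_n$, and turns $\Gamma_f$ into the graph of $t^{-1}f(tz)$. Since $t$ is transcendental over $\C$, the generic member of the family $t^{-1}f(tz)$, $t\in\C^*$, is quantizable. Now apply statement 2. $\Box$

\medskip

{\bf Proof of Theorem \ref{T2}}. $(1\Rightarrow2)$ Take the bimodule used in the proof of Theorem \ref{T1}.

$(2\Rightarrow1)$ By Theorem \ref{T4} and Lemma \ref{proj}, the bimodule $M$ is projective of rank one on the right. For large $r$, the left action gives a homomorphism $\varphi:M_r(A_n)\ra\End_{A_n}(M^r)\simeq M_r(A_n)$. By Lemma \ref{proj}.(2), $\cl(\varphi)=f$.

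$(3\Rightarrow2)$ Let $\varphi$ be the given endomorphism. Adjoin $t=\sqrt\hbar$ to $\Frac(\CO)$, and enlarge $\CO$ accordingly. In the generators $Z_i/t$, $\varphi$ becomes an endomorphism of $M_r(A_n)$ over $\Frac(\CO)$. Let $g$ be its classical limit, and put $h(z)=t\,g(z/t)$. By Theorem \ref{T3}.(1), $h$ is quantizable.

For almost all $\m$ we have $\varphi(Z_i)^p=h_i^{[p]}$. The left-hand side is regular at the closed point of $\CO$, with value $f_i^p$. Hence $h$ has coefficients in $\CO$ and specializes to $f$. By Theorem \ref{T3}.(2), $f$ is quantizable.

$(2\Rightarrow3)$ Let $P$ be the $A_n^\hbar(\CK)$-bimodule of Corollary \ref{hbar}. Let $\CO\subset\CK$ be the local ring of a zero of $\hbar$, let $\pi$ be a uniformizer, and put $A=A_n^\hbar(\CO)$. Then $A/\pi A=\C[z]$. The $\pi$-adic valuation $\nu$ extends to $\Frac(A)$, with residue field $\C(z)$.

By Lemma \ref{proj}, applied after rescaling the generators, $P$ is projective of rank one on the right. So we may regard $P$ as a right ideal of $A[\pi^{-1}]$. The left action of $Z_i$ is then multiplication by an element $q_i\in\Frac(A)$. Modulo almost all $\m$ we have $q_i^p=f_i^{[p]}$. Hence $\nu(q_i)=0$, and the residue of $q_i$ is $f_i$.

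It follows that the right ideal $\Lambda=P\cap A$ is stable under all the $q_i$. The quotient $I=\Lambda/\pi\Lambda$ is a nonzero ideal of $\C[z]$, on which $q_i$ acts as $f_i$.

\medskip

{\em Claim: $I$ is a projective $\C[z]$-module.}

\medskip

Let $g_i\in A$ be a lift of $f_i$, and define $D_i(u)=q_iu-ug_i$ for $u\in\Lambda$. Then $D_i\Lambda\subseteq\pi\Lambda$, and
$$D_i(ua)=D_i(u)a+u[g_i,a],\qquad [g_i,a]\in\hbar A,\qquad\mbox{for all } a\in A.$$
Suppose that $D_i\Lambda\subseteq\pi^j\Lambda$ with $j<\nu(\hbar)$. Then $\pi^{-j}D_i$ induces a $\C[z]$-linear endomorphism of $I$. As $\C[z]$ is integrally closed, this is multiplication by a polynomial. Adding $\pi^j$ times a lift of that polynomial to $g_i$ increases $j$. So we may assume that $D_i\Lambda\subseteq\hbar\Lambda$.

Now $\hbar^{-1}D_i$ induces an operator on $I$ that satisfies the Leibniz rule for the vector field $\{f_i,\cdot\}$. These $2n$ vector fields form a basis of the tangent bundle, because $f$ is symplectic. So $I$ carries a connection. A coherent sheaf with a connection on a smooth complex variety is locally free, which proves the Claim.

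\medskip

For $i>0$, the module $\Ext^i_A(\Lambda,A)$ is finitely generated. It is killed by a power of $\pi$, since $P$ is projective. Its quotient by $\pi$ embeds in $\Ext^i_{\C[z]}(I,\C[z])=0$. So it vanishes, and $\Lambda$ is projective of rank one. For large $r$, the left action gives an endomorphism
$$M_r(A)\ra\End_A(\Lambda^r)\simeq M_r(A),$$
whose reduction modulo $\pi$ sends $z_i$ to $f_i$. $\Box$

\medskip

{\it Question 2. Does Theorem \ref{T4} hold for every smooth closed Lagrangian subvariety $L$ with $H^1(L,\C)=0$ in place of $\Gamma_f$?}

\medskip

{\it Question 3. Is there an algorithm that decides whether a given Poisson endomorphism with rational coefficients is quantizable?}

\end{document}
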